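# Forbidden patterns and group actions

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper has two aims. The first is to show that forbidden order patterns are not confined to dimension one: every doubling metric space carries a linear order in which each bi-Lipschitz or quasisymmetric map omits some permutation. The second is to turn this into an obstruction to group actions. We construct a nontrivial, finitely presented, torsion-free group such that, in every nontrivial action on a linearly ordered set, some generator realizes all permutations. This group has no nontrivial bi-Lipschitz or quasisymmetric action on any doubling space, and no nontrivial piecewise continuous action on the circle. Random groups built on randomly chosen expanders have the same property, up to a quotient of order two. This answers questions of Fisher and Silberman in the Lipschitz and quasiconformal categories.

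*Keywords:* Order patterns. Lipschitz actions. Doubling spaces. Random groups.

## 1 Introduction

A map given by a simple rule cannot rearrange points in every conceivable way. Amigó, Elizalde and Kennel [1], building on [4], based a theory of forbidden patterns on this fact. The orbits of a piecewise monotone interval map realize only exponentially many of the $L!$ order patterns of length $L$. Hence some pattern never occurs, and neither does any longer pattern that grows out of it. For shifts, they traced the phenomenon to the preservation of the lexicographic order among sequences with the same first symbol. We apply the same comparison, exponential against factorial, to a different question: which groups can act on a given kind of space? The orbit of a group is a graph, and the relations of the group can force a prescribed finite graph to map into every orbit. If the available maps have forbidden patterns, most graphs cannot be accommodated.

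Fisher and Silberman [11, Sect. 4.2] asked whether some finitely generated, or even finitely presented, torsion-free group has no nontrivial action on any compact manifold, by diffeomorphisms or by homeomorphisms. They also asked whether this is typical of random groups, as Gromov had conjectured for smooth actions. They proved both statements for smooth volume-preserving actions. The later work on Zimmer's conjecture [6, 7] excludes faithful differentiable actions of groups that contain lattices of arbitrarily high rank. All these arguments rest on the derivative cocycle. Without derivatives, the known obstructions valid in all dimensions use large finite subgroups [11, Sect. 4.1], and so say nothing about torsion-free groups. Random groups are also known to be rigid for isometric actions on uniformly convex spaces [20] and on hyperbolic spaces [13].

We answer both questions for bi-Lipschitz and for quasiconformal actions, and we do not need the space to be a manifold. Our main result (Proposition 4 and Corollary 1) is the following. *There is a nontrivial finitely presented torsion-free group all of whose actions by piecewise bi-Lipschitz or piecewise quasisymmetric bijections of doubling metric spaces are trivial, as are all its actions by piecewise monotone bijections of linearly ordered sets.* Moreover, *in Gromov's graph model with randomly chosen expanders, almost surely every such action factors through a group of order at most two* (Proposition 3).

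Doubling spaces include all subsets of Euclidean spaces, all compact Lipschitz manifolds and the boundaries of hyperbolic groups. To our knowledge no finitely generated group, with or without torsion, was known to have no faithful bi-Lipschitz action on a doubling space. Nor do we know of an earlier finitely generated group that does not embed in the group of piecewise continuous transformations of the circle; Cornulier [9] obtained restrictions when the pieces carry a geometric structure.

The results have two limits. They do not cover arbitrary homeomorphisms of manifolds of dimension at least two. In fact, on general doubling spaces they fail for Hölder maps of any exponent below one (Example 5). Also, in the random model the graphs must be random as well as their labels, so we make no claim about a particular explicit family of expanders.

The closest earlier work is that of Bonnet, Geniet, Tessera and Thomassé [5], which builds on [14, 18]. They showed that a group has finite twin-width exactly when it can be ordered so that each translation avoids a pattern. By a counting argument they found a group with no such order, and by Higman's theorem a finitely presented one. We borrow this strategy. Their result concerns the action of the group on itself, whereas an action on a space need not have any free orbit, and stabilizers may collapse the embedded graphs. Controlling that collapse is our main task. The other new ingredient is the passage from metric distortion to forbidden patterns; a related degree bound at a single scale is due to Vigolo [23].

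Sect. 2 introduces labelled graphs and random groups. Sect. 3 defines the forbidden patterns of a bijection, and Sect. 4 shows that they exist on doubling spaces. Sect. 5 treats random groups, and Sect. 6 constructs the finitely presented example and draws the consequences.

## 2 Labelled graphs and random groups

Let $F$ be the free group on a set $S$ of $k\ge2$ generators, and let $\mathcal A=S\cup S^{-1}$. Groups act on the right. A word over $\mathcal A$ is *even* if its length is even.

A *$(\Delta,h)$-expander* is a simple graph $\Theta=(V,E)$, with $n$ vertices and all degrees between $3$ and $\Delta$, in which at least $h|U|$ edges leave each set $U\subset V$ with $|U|\le n/2$. Here $h>0$, so $\Theta$ is connected.

Fix $j\ge1$. A *labelling* assigns to each edge $e=(u,v)$, oriented once and for all, a word $w_e\in\mathcal A^j$. Read from $v$ to $u$, the edge carries $w_e^{-1}$. The group $G(\Theta)$ is the quotient of $F$ by the labels of all closed paths.

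In the *graph model* [12] one takes an infinite sequence $\Theta_1,\Theta_2,\dots$, chooses all labels independently and uniformly in $\mathcal A^j$, and imposes all the resulting relations. The random group $G$ is then a quotient of each $G(\Theta_i)$. We write $G^+$ for the image of the even words, a subgroup of index at most two. When $j$ is even the index is two, so $G$ does act nontrivially on two points.

Suppose that the degrees are bounded and the girths tend to infinity and are comparable to the diameters. Then, for large $j$ and a sufficiently sparse subsequence, $G$ is infinite with positive probability [12, 2, 10]. We will not use this in the proofs, but it explains why we want many expanders of large girth.

**Lemma 1.** Let $\mathcal C_n$ be the set of isomorphism types of $(7,\frac12)$-expanders with $n$ vertices and girth at least $\frac12\log_7n$. Then $|\mathcal C_n|^{1/n}\to\infty$ along an infinite set of values of $n$.

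*Proof.* For infinitely many $n$, the $6$-regular Ramanujan graphs of [17] provide a member $B$ of $\mathcal C_n$. Add $q=\lfloor n/4\rfloor$ edges to $B$, one at a time. Each new edge joins two vertices that still have degree $6$ and lie at distance greater than $\frac12\log_7n$ in the current graph. The result belongs to $\mathcal C_n$.

At every step at least $n/2$ vertices have degree $6$, and a ball of radius $\frac12\log_7n$ has at most $2\sqrt n$ vertices. So for large $n$ there are at least $n^2/16$ choices per step, and we obtain at least $(n^2/16)^q/q!\ge(n/4)^q$ graphs.

The connected graph $B$ has at most $n7^n$ embeddings into a given graph with $n$ vertices and maximum degree $7$. Each isomorphism type therefore arises at most $n7^n$ times. $\square$

The graphs in $\mathcal C_n$ have diameter $O(\log n)$, by expansion. Random graphs are also used to define groups, in a different way, in [16].

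It will be convenient to draw labels from smaller sets of words.

**Definition.** A nonempty set $W\subset\mathcal A^j$ is *separating* if the following holds in every action of $F$: whenever all words of $W$ send a point $y$ to one and the same point, the even words fix the orbit of $y$ pointwise.

**Lemma 2.** The set $\mathcal A^j$ is separating. So is the set of reduced words $c_1c_2c_3c_4c_5$ with $c_1$ and $c_5$ prescribed.

*Proof.* It is enough to find a point $z$ in the orbit of $y$ that all letters send to the same point $z'$. Indeed, all letters then send $z'$ to $z$, so the orbit is $\{z,z'\}$ and even words fix it.

For $\mathcal A^j$, varying only the first letter shows that $z=y$ will do.

For the second set, recall that there are at least four letters. Any two admissible values of $c_2$ can be completed by the same $c_3,c_4$. Hence $z=yc_1c_2$ does not depend on the admissible letter $c_2$. Any two values of $c_3$ can be completed by the same $c_2,c_4$, since at most three values of each are excluded. Hence $zc_3$ does not depend on $c_3$. $\square$

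## 3 Forbidden order patterns

Let $(Y,<)$ be a linearly ordered set and $g$ a map from a subset of $Y$ to $Y$. We say that $g$ *realizes* the permutation $\pi=[\pi_0,\dots,\pi_{L-1}]$ if there are points $y_0<\dots<y_{L-1}$ with

$$g(y_{\pi_0})<\dots<g(y_{\pi_{L-1}}).$$

Otherwise $\pi$ is a *forbidden pattern* of $g$. Unlike in [1], the points need not lie on one orbit.

**Example 1.** Among $N+1$ sequences on $N$ symbols, two start with the same symbol, and the shift preserves their lexicographic order. This is the rule (R4) of [1]. Hence $[N,\dots,1,0]$ is forbidden for the shift. $\square$

The *grid* $\gamma_t$ is the pattern of length $t^2$ realized by points $x_{ab}$, $1\le a,b\le t$, that are ordered lexicographically by $(a,b)$ while their images are ordered lexicographically by $(b,a)$. Selecting the points $x_{a,\sigma(a)}$, for a permutation $\sigma$, shows that a map realizing $\gamma_t$ realizes every pattern of length $t$. So a map with a forbidden pattern has $\gamma_t$ forbidden for all large $t$.

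We use the theorem of Marcus and Tardos [18]: *for each $\pi$ there is $c(\pi)\ge1$ such that at most $c(\pi)^L$ permutations of length $L$ avoid $\pi$.* In particular, the maps for which $\pi$ is forbidden realize, all together, at most $c(\pi)^L$ patterns of length $L$.

**Lemma 3.** (a) Let $g:Y\to Y$ be injective. If $Y$ is a finite union of subsets on each of which $g$ has a forbidden pattern, then $g$ has a forbidden pattern.

(b) Let $g$ be a product of at most $\ell$ factors, each of which is a bijection of $Y$ with forbidden pattern $\pi$, or the inverse of one. Then $\gamma_t$ is forbidden for $g$ whenever $t\ge3c(\pi)^\ell$.

*Proof.* (a) We may assume that there are $q$ disjoint pieces with a common forbidden pattern $\pi$. A pattern of length $L$ is determined by the piece of each point, the piece from which each image comes, and the pattern within each piece. So $g$ realizes at most $(q^2c(\pi))^L$ patterns, which is less than $L!$ for large $L$.

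(b) Patterns compose and invert together with the maps. So $g$ realizes at most $c(\pi)^{\ell t}\le(t/3)^t<t!$ patterns of length $t$. $\square$

**Definition.** An action of a finitely generated group on a set $Y$ is *restricted* if $Y$ has a linear order in which every generator has a forbidden pattern. By Lemma 3(b), every element then has one. An action of a quotient of $F$ is *$t$-restricted* if, in some order, $\gamma_t$ is forbidden for all $s\in S$.

**Example 2.** Call a bijection of a linearly ordered set *piecewise monotone* if the set is a finite union of subsets on which it is increasing or decreasing. On each piece $[1,0]$ or $[0,1]$ is forbidden. By Lemma 3(a), actions by such bijections are restricted. $\square$

## 4 Order patterns and doubling spaces

A metric space $(X,d)$ is *doubling* if every ball can be covered by a bounded number of balls of half the radius. By Assouad's theorem [3], there are then $N$, $c_0$ and a map $\iota:X\to\mathbb R^N$ such that

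$$c_0^{-1}d(x,y)^{1/2}\le|\iota(x)-\iota(y)|\le c_0\,d(x,y)^{1/2}.\tag{1}$$

For sets, $I<I'$ means that every point of $I$ precedes every point of $I'$.

**Lemma 4.** A doubling space has a linear order with the following property. For each $\theta>0$ there is $M(\theta)$ such that, if $\rho>0$ and the sets $I_1<\dots<I_t$ all have diameter greater than $\theta\rho$ and all meet a set $U$ of diameter at most $\rho$, then $t\le M(\theta)$.

*Proof.* Consider first $\mathbb R^N$. Order the $2^N$ half-open orthants arbitrarily, and fix an order on the $2^N$ children of a half-open dyadic cube. Two distinct points of one orthant lie in a smallest common dyadic cube, and we compare them according to the children that contain them. On the unit cube, this is the lexicographic order of the shift space on $2^N$ symbols. Every dyadic cube is an interval of this order.

Take the largest dyadic cubes of diameter at most $\theta\rho$. At most $(2\sqrt N/\theta+2)^N$ of them meet $U$. If one of them met three of the sets $I_i$, it would contain the middle one, which is too large. So $t\le2(2\sqrt N/\theta+2)^N$.

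For a general doubling space, pull this order back by $\iota$. By (1), the hypotheses pass to the images, with $c_0\rho^{1/2}$ in place of $\rho$ and $c_0^{-2}\theta^{1/2}$ in place of $\theta$. $\square$

An injective map $g$ from a subset of $X$ to $X$ is *weakly quasisymmetric* if, for some $H\ge1$,

$$d(x,y)\le d(x,z)\quad\Longrightarrow\quad d(g(x),g(y))\le H\,d(g(x),g(z)).\tag{2}$$

Bi-Lipschitz maps and quasisymmetric maps satisfy (2). An injective map $X\to X$ is *piecewise weakly quasisymmetric* if $X$ is a finite union of subsets on which (2) holds. The subsets are arbitrary, and no continuity is required.

**Proposition 1.** In the order of Lemma 4, every piecewise weakly quasisymmetric map has a forbidden pattern.

*Proof.* By Lemma 3(a), we may assume that $g$ satisfies (2). Suppose that points $x_{ab}$ realize $\gamma_t$, where

$$t>\max\{2,\ M(1/3),\ M(1/(3H))\}.$$

The rows $R_a=\{x_{ab}:1\le b\le t\}$ satisfy $R_1<\dots<R_t$. The columns $Q_b=\{x_{ab}:1\le a\le t\}$ satisfy $g(Q_1)<\dots<g(Q_t)$. Every row meets every column.

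Let $R$ be a row of least diameter $r>0$, and put $\rho=\operatorname{diam}g(R)>0$. All the sets $g(Q_b)$ meet $g(R)$. By Lemma 4, some column $Q$ has $\operatorname{diam}g(Q)\le\rho/(3H)$. Let $x$ be the common point of $R$ and $Q$.

We claim that $\operatorname{diam}Q<2r$. Otherwise some $z\in Q$ has $d(x,z)\ge r$. Then (2) gives, for every $y\in R$,

$$d(g(x),g(y))\le H\,d(g(x),g(z))\le\rho/3,$$

so that $\rho\le2\rho/3$, which is absurd.

Thus the $t$ rows, each of diameter at least $r$, all meet a set of diameter less than $2r$. Lemma 4 gives $t\le M(1/3)$, a contradiction. $\square$

**Example 3.** Quasiconformal homeomorphisms of $\mathbb R^N$, $N\ge2$, are quasisymmetric, and those of a closed Riemannian manifold of dimension at least two are locally quasisymmetric [15]. So actions by such maps are restricted. The same holds for actions by bi-Lipschitz homeomorphisms of a compact manifold and by piecewise isometries of a polytope.

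Combined with the characterization in [5], Proposition 1 also shows that a finitely generated group has finite twin-width as soon as it has one such action with a free orbit. $\square$

## 5 Order patterns and random groups

We now describe what a restricted action looks like along a labelled graph. Put $K=(2k)^{j+1}$, which bounds the number of words of length at most $j$. Each edge $e$ is given a separating set $W_e\subset\mathcal A^j$ containing its label.

A *$t$-table* of size $m$ is the ordered set $\{1,\dots,m\}$ together with $k$ partially defined injections of it into itself, indexed by $S$, none of which realizes $\gamma_t$. The letter $s^{-1}$ acts by the inverse injection, and words act wherever they are defined. An injection is determined by its domain, its range and its pattern. So, with $c=c(\gamma_t)$,

$$\#\{t\text{-tables of size }m\}\le(4c)^{km}.\tag{3}$$

**Definition.** A labelled graph *fits* a table if there is a map $f$ from $V$ to the table such that:

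(F1) $f(u)w_e=f(v)$ for every edge $e=(u,v)$.

(F2) For every edge $e=(u,v)$, some word of $W_e$ does not send $f(u)$ to $f(v)$.

(F3) Every element of the table is $f(v)w$ for some vertex $v$ and some word $w$ of length at most $j$.

Note that $f$ need not be injective.

**Lemma 5.** If a connected labelled graph $\Theta$ fits no $t$-table, then the even words act trivially in every $t$-restricted action of $G(\Theta)$.

*Proof.* Suppose that an even word moves a point $y$. Fix a root vertex, and let $f(v)$ be the image of $y$ under the label of a path from the root to $v$. This does not depend on the path, because closed paths are relations.

Restrict the order and the generators to the finite set of points $f(v)w$ with $|w|\le j$. We obtain a $t$-table for which (F1) and (F3) hold. Condition (F2) holds because $W_e$ is separating and $f(u)$ lies in the orbit of $y$. $\square$

The next result is the core of the argument. Small tables are excluded by the randomness of the labels, and large tables by the abundance of graphs.

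**Proposition 2.** Given $k,j,\Delta,h,t$, there is a constant $C$ with the following property. For each $n$, let $\Theta$ be a $(\Delta,h)$-expander with $n$ vertices outside a certain set of at most $C^n$ isomorphism types. If the labels are chosen independently and uniformly in any given sets $W_e$, then $\Theta$ fits some $t$-table with probability at most $e^{-n/(4K)}$.

*Proof.* Put $\varepsilon=1/(4Kk\log(16c))$. We distinguish two cases according to the size $m$ of the table.

*Tables with $m\le\varepsilon n$.* Fix a rooted spanning tree of $\Theta$ and condition on its labels. By (F1), the table and the value at the root determine $f$, and hence determine whether (F2) holds. By (3), the number of choices of table and root value is at most

$$\sum_{1\le m\le\varepsilon n}m(4c)^{km}\le(16c)^{k\varepsilon n}=e^{n/(4K)}.$$

Consider a choice for which $f$ is defined and satisfies (F2). At least $n/2$ edges lie outside the tree. On each of them one word of $W_e$ violates (F1), and $|W_e|\le K$. So (F1) holds with probability at most $(1-1/K)^{n/2}\le e^{-n/(2K)}$. Summing over the choices gives the stated bound.

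*Tables with $m>\varepsilon n$.* We show that only exponentially many isomorphism types fit such a table under any labelling at all. These will be the exceptional types.

By (F3), we have $m\le Kn$ and $|f(V)|\ge\beta n$, where $\beta=\varepsilon/K$. Call two elements $y,y'$ of the table *neighbours* if $y'=yw$ for some $w\in\mathcal A^j$. This relation is symmetric, each element has at most $K$ neighbours, and $f$ sends adjacent vertices to neighbours. Put

$$n_y=|f^{-1}(y)|,\qquad\psi(v)=\log n_{f(v)}.$$

We first show that the mean of $\psi$ is bounded, so that $f$ does not collapse the graph much.

Suppose that $0<n_{y'}\le n_y$. At most $\Delta n_{y'}$ edges join the two fibres, and $\psi$ changes by $\log(n_y/n_{y'})\le n_y/n_{y'}$ along each. Their total contribution is thus at most $\Delta n_y$. Summing over $y$ and its neighbours,

$$\sum_{(u,v)\in E}|\psi(u)-\psi(v)|\le K\Delta n.$$

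Let $\psi_0$ be a median of $\psi$. Apply the expansion inequality to the sets $\{\psi>x\}$ for $x\ge\psi_0$ and $\{\psi<x\}$ for $x\le\psi_0$, and integrate in $x$. This gives

$$\sum_{v\in V}|\psi(v)-\psi_0|\le Bn,\qquad B=K\Delta/h.\tag{4}$$

At most $\beta n/2$ fibres have more than $2/\beta$ elements, while at least $\beta n$ fibres are nonempty. So at least $\beta n/2$ vertices have $\psi\le\log(2/\beta)$. By (4), $\psi_0\le\log(2/\beta)+2B/\beta$. Using (4) again,

$$\prod_{v\in V}n_{f(v)}\le e^{B'n},\qquad B'=\log(2/\beta)+2B/\beta+B.\tag{5}$$

Now we count the graphs. By (3), there are exponentially many tables of size at most $Kn$. For each there are at most $2^{(K+1)n}$ lists $(n_y)$ with sum $n$, and we need only those satisfying (5).

Identify $V$ with the set of pairs $(y,i)$, $1\le i\le n_y$. Record each edge at an endpoint $v$ whose fibre is at least as large as that of the other endpoint. The other endpoint then lies in a known set of at most $Kn_{f(v)}$ vertices. At most $\Delta$ edges are recorded at each vertex. So, for a given table and list, the number of graphs is at most

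$$\prod_{v\in V}\bigl(1+Kn_{f(v)}\bigr)^\Delta\le(2K)^{\Delta n}e^{\Delta B'n}.$$

The product of these three counts is at most $C^n$. $\square$

**Proposition 3.** Let $n_1<n_2<\cdots$, and let $\mathcal D_i$ be a set of isomorphism types of $(\Delta,h)$-expanders with $n_i$ vertices, such that $|\mathcal D_i|^{1/n_i}\to\infty$. Choose $\Theta_i$ uniformly in $\mathcal D_i$. Then almost every sequence $(\Theta_i)$ has the following property. For all $k\ge2$ and $j\ge1$ and every infinite subsequence, the random group $G$ of the graph model is almost surely such that $G^+$ acts trivially in every restricted action of $G$.

*Proof.* Fix $k,j,t$. The probability that $\Theta_i$ is exceptional in Proposition 2 is at most $C^{n_i}/|\mathcal D_i|$, which is summable. By the Borel–Cantelli lemma, almost surely, for every triple $(k,j,t)$ only finitely many $\Theta_i$ are exceptional. Fix such a sequence and a subsequence, and take $W_e=\mathcal A^j$.

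For each $t$, the probability that the labelled graph $\Theta_i$ fits a $t$-table tends to $0$. So almost surely, for every $t$, some graph of the subsequence fits no $t$-table.

A restricted action of $G$ is $t$-restricted for some $t$, and it is an action of $G(\Theta_i)$ for every graph of the subsequence. Lemma 5 completes the proof. $\square$

By Lemma 1, the proposition applies to uniformly random expanders of logarithmic girth, for which the model produces infinite groups.

## 6 Order patterns and finitely presented groups

For the finitely presented example we need labelled graphs that can be found by an algorithm and whose groups are certifiably nontrivial.

Subdivide each edge of a labelled graph so that every new edge carries one letter. The resulting graph $\Gamma$ is *reduced* if the letters read on leaving any vertex are distinct. A *piece* is a word read on two different non-backtracking paths of $\Gamma$.

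We use Gromov's graphical small cancellation theorem, as proved by Ollivier [21, Theorem 1]. *Let $\Gamma$ be finite, connected and reduced, with all degrees at least two, and suppose that every piece is shorter than one sixth of the girth. Then the group defined by $\Gamma$ is torsion-free and hyperbolic, and no nonempty reduced word shorter than the girth is trivial in it.*

The proof of the next lemma is a variant of the random labelling argument of [12, 22].

**Lemma 6.** Let $k=7^{60}$ and fix $s\in S$. There is an algorithm which, given $t$, produces a finite presentation on $S$ of a torsion-free hyperbolic group $G_t$ in which $s^2\ne1$, and such that $s^2$ acts trivially in every $t$-restricted action of $G_t$.

*Proof.* Take $n$ large in the infinite set given by Lemma 1. Choose $\Theta\in\mathcal C_n$ that is not exceptional in Proposition 2 for $j=5$. Prescribe the first and last letters of every label so that the letters read on leaving any vertex of $\Theta$ are distinct. Let $W_e$ consist of the reduced words of length $5$ with these end letters; it is separating by Lemma 2.

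Choose the labels independently and uniformly in the sets $W_e$. The subdivided graph $\Gamma$ is reduced. Call an edge of $\Gamma$ *inner* if it carries one of the three middle letters of a label. Given all other letters, the letter of an inner edge is uniform on at least $2k-2$ values.

Put $\ell=\lfloor\frac14\log_7n\rfloor$, which is less than one sixth of the girth of $\Gamma$. Consider two different non-backtracking paths $e_1\dots e_\ell$ and $e'_1\dots e'_\ell$. Neither repeats an edge. If they have the same label, then $e_i$ and $e'_i$ are different unoriented edges for every $i$. Indeed, opposite orientations would give inverse letters, and equal orientations would force the paths to coincide, because $\Gamma$ is reduced. So we need only consider pairs of paths with this property.

For large $\ell$, at least $\ell/2$ of the edges $e_i$ are inner. Say that two such indices $i,i'$ conflict if $e'_i=e_{i'}$ or $e'_{i'}=e_i$ as unoriented edges. Each index has at most two conflicts, so there is a conflict-free set $I$ of at least $\ell/6$ indices.

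Condition on all letters except those of the edges $e_i$, $i\in I$. Equality of the two labels then prescribes each of the remaining letters. It therefore has probability at most $(2k-2)^{-\ell/6}$.

There are at most $35n\cdot7^\ell$ non-backtracking paths of length $\ell$, and $n\le7^{4\ell+4}$. Hence a piece of length $\ell$ exists with probability

$$O\bigl(7^{10\ell}(2k-2)^{-\ell/6}\bigr),$$

which tends to $0$. By Proposition 2, the probability of fitting a $t$-table also tends to $0$.

Thus some labelled graph, of girth at least three, satisfies the small cancellation hypotheses and fits no $t$-table. Both conditions are decidable, since by (F3) only tables of size at most $Kn$ need be examined. An exhaustive search therefore finds such a graph $\Theta$. Put $G_t=G(\Theta)$, and apply the small cancellation theorem and Lemma 5. $\square$

We also need two embedding theorems.

(E1) *Every recursively presented torsion-free group embeds in a finitely presented torsion-free group.* This is Higman's theorem with control of torsion [8].

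(E2) *If $Q$ is finitely presented and $1\ne z\in Q$, then $Q$ embeds in a finitely presented group that is the normal closure of $z$* [19, Lemma 3.6]. The group constructed there is an amalgam of $Q*F_2$ with $F_2$, where $F_2$ is free of rank two. So it is torsion-free when $Q$ is.

**Proposition 4.** There is a nontrivial finitely presented torsion-free group $P$ all of whose restricted actions are trivial. It can be chosen to contain any given finitely presented torsion-free group.

*Proof.* Put $t_i=2^{i^2}$ for $i\ge1$. Amalgamate all the groups $G_{t_i}$ along their infinite cyclic subgroups $\langle s^2\rangle$, identifying the elements $s^2$ with a single element $z\ne1$. The resulting group $Q_0$ is torsion-free. By Lemma 6 it has a recursively enumerable presentation on generators $g_1,g_2,\dots$, where those of $G_{t_i}$ have indices at most $ki$.

Let $Q_1$ be the HNN extension of $Q_0*\langle a,b\rangle$ with stable letter $\tau$ and relations

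$$\tau^{-1}(b^{-r}ab^r)\tau=g_r\,b^{-r}ab^r\qquad(r\ge1).$$

This is a genuine HNN extension: the elements $b^{-r}ab^r$ form a free basis, and so do the elements $g_rb^{-r}ab^r$, which project onto them. The group $Q_1$ is torsion-free, recursively presented, and generated by $a,b,\tau$. In these generators $g_r$ has length at most $4r+4$. So the generators of $G_{t_i}$ have length at most $8ki$.

Embed $Q_1$ in a finitely presented torsion-free group by (E1), take the free product with the given group, and apply (E2) to $z$. Let $P$ be the result.

Consider a restricted action of $P$. The elements $a,b,\tau$ have a common forbidden pattern $\pi$. For large $i$ we have

$$t_i=2^{i^2}\ge3c(\pi)^{8ki},$$

so by Lemma 3(b) the action of $G_{t_i}$ is $t_i$-restricted. By Lemma 6, $z$ acts trivially. Since $P$ is the normal closure of $z$, the whole action is trivial. $\square$

**Corollary 1.** Every action of $P$ of either of the following kinds is trivial:

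(a) by piecewise weakly quasisymmetric bijections of a doubling metric space;

(b) by piecewise monotone bijections of a linearly ordered set.

In particular, $P$ has no nontrivial action by bi-Lipschitz homeomorphisms of a compact manifold, or by quasiconformal homeomorphisms of a closed Riemannian manifold of dimension at least two. For the random groups of Proposition 3, almost surely every action of these kinds factors through $G/G^+$.

*Proof.* These actions are restricted, by Proposition 1 and Examples 2 and 3. Apply Propositions 4 and 3. $\square$

**Remark.** The groups $G_t$ of Lemma 6 are hyperbolic, but $P$ cannot be replaced by a non-elementary hyperbolic group. Such a group acts nontrivially by quasisymmetric maps on its boundary, which is doubling.

**Example 4.** Let $\mathrm{PC}(S^1)$ be the group of piecewise continuous transformations of the circle, two of which are identified if they agree outside a finite set [9]. It acts faithfully on the set $[0,1)\times\{-,+\}$ of left and right germs of arcs. In the lexicographic order on this set, the action is piecewise monotone. So every homomorphism $P\to\mathrm{PC}(S^1)$ is trivial. $\square$

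**Example 5.** Corollary 1(a) fails for Hölder maps, even on the line. Let a group have $k$ generators, put $\kappa=2k$, and take $\lambda\ge4$. Place the elements of word length $r$ at distinct points

$$\lambda^{-r}(1+i\kappa^{-r}),\qquad0\le i<\kappa^r,$$

and add the point $0$. The group acts faithfully on this compact set by right multiplication, fixing $0$.

Let $x>y$ be two of its points, with $x$ of word length $r$. Then $x-y\ge\frac12(\lambda\kappa)^{-r}$, while their images under a letter $s$ lie in $[0,2\lambda^{1-r}]$. Hence

$$|xs-ys|\le4\lambda\,|x-y|^\alpha,\qquad\alpha=\frac{\log\lambda}{\log(\lambda\kappa)}.$$

Since $\alpha\to1$ as $\lambda\to\infty$, every finitely generated group, including $P$, acts faithfully on a compact subset of $\mathbb R$ with generators that are bi-Hölder of any prescribed exponent below one. $\square$
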